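\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,xcolor,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\definecolor{darkred}{rgb}{0.7,0,0}
\newcommand{\defn}[1]{{\color{darkred}\emph{#1}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Sym}{\mathsf{Sym}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ch}{\mathrm{ch}}

\begin{document}
\title{Positive specializations of Schubert classes\\ for Kac--Moody flag varieties}
\author{Claude}
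\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Edrei--Thoma theorem classifies the real characters of the cohomology of the infinite Grassmannian that are nonnegative on Schubert classes. Nazarov, Yeliussizov, and Marberg proved shifted and $K$-theoretic versions. We solve this classification problem for the cohomology and the $K$-theory of the flag variety of every symmetrizable Kac--Moody group. In both theories the positive specializations correspond bijectively to the isotropic vectors in the closed imaginary cone of the Weyl group, and each one is given by an explicit infinite product. As an application, we find the Martin boundary of the Bruhat order and all harmonic functions on its filtered version. For a Lorentzian Weyl group, the boundary is the limit set of the group.
\end{abstract}

\section{Introduction}

This article carries the classification of positive specializations of Schubert classes from infinite Grassmannians to the flag varieties of all symmetrizable Kac--Moody groups. We first recall the known cases. We then state the main theorem and its consequences for harmonic functions.

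\subsection{Positive specializations}

An algebra morphism from a real algebra to $\RR$ is called a \defn{specialization}. It is \defn{positive} for a given basis if it takes nonnegative values on that basis. The model example is the algebra $\Sym$ of symmetric functions, which is generated by the power sums $p_k$ and has the Schur functions as a basis.

\begin{theorem}[Edrei--Thoma \cite{Edrei,Thoma}]\label{et-thm}
A specialization $\varphi$ of $\Sym$ is nonnegative on all Schur functions if and only if there are real numbers $a_n,b_n,\gamma\geq 0$ with
\[
\textstyle \varphi(p_1)=\gamma+\sum_n(a_n+b_n)<\infty
\quad\text{and}\quad
\varphi(p_k)=\sum_n\bigl(a_n^k+(-1)^{k-1}b_n^k\bigr)\text{ for }k\geq 2.
\]
\end{theorem}

The Schur functions are the Schubert classes in the cohomology of the infinite Grassmannian. Nazarov \cite{Nazarov} proved the corresponding theorem for maximal isotropic Grassmannians. Yeliussizov \cite{Yel} lifted Theorem~\ref{et-thm} to $K$-theory, and Marberg \cite{Marberg} did the same for Nazarov's theorem. Results of this kind are also known for the homology of the affine Grassmannian in type A \cite{LT,Rietsch}, for Macdonald functions \cite{Matveev}, and for inhomogeneous $q$-Whittaker functions \cite{GY}.

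All of these results concern bases of symmetric functions. A general flag variety has no such model for its Schubert classes, and its cohomology ring need not be finitely generated. We show that its positive specializations still have a simple description.

\subsection{Kac--Moody flag varieties}

Fix a finite set $I$ and a symmetrizable generalized Cartan matrix $(a_{ij})_{i,j\in I}$. Let $X$ be the flag variety of the associated complex Kac--Moody group. Let $W$ be the Weyl group, with simple reflections $s_i$ and length function $\ell$.

Write $\cO^w$ for the $K$-theory class of the Schubert variety of codimension $\ell(w)$ indexed by $w\in W$, and set $G_w=(-1)^{\ell(w)}\cO^w$. By a theorem of Baldwin and Kumar \cite{BK}, we have
\[
\textstyle G_uG_v=\sum_{w\in W}c_{uv}^wG_w
\]
for nonnegative integers $c_{uv}^w$. The sum may be infinite, and it involves only $w$ with $\ell(w)\geq\ell(u)+\ell(v)$. The terms where equality holds give the product of the Schubert classes $\sigma_u$ and $\sigma_v$ in cohomology.

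\begin{definition}
Let $\beta\geq 0$. A \defn{$\beta$-positive specialization} is a map $\varphi:W\to\RR_{\geq0}$ with $\varphi(1)=1$ and
\begin{equation}\label{mult-eq}
\textstyle \varphi(u)\varphi(v)=\sum_{w\in W}\beta^{\ell(w)-\ell(u)-\ell(v)}c_{uv}^w\,\varphi(w)\quad\text{for all }u,v\in W.
\end{equation}
\end{definition}

The case $\beta=0$ is cohomology and the case $\beta=1$ is $K$-theory. The parameter $\beta$ has the same role as in \cite{Marberg}.

Let $V$ be the real vector space with a basis of simple coroots $\alpha_i^\vee$, and let $\omega_i\in V^*$ be the dual basis. Set $\alpha_j=\sum_ia_{ij}\omega_i$ and $\rho=\sum_i\omega_i$. The group $W$ acts on $V$ by $s_ih=h-\alpha_i(h)\alpha_i^\vee$. It preserves a symmetric bilinear form with $(\alpha_i^\vee,h)=\kappa_i\alpha_i(h)$ for some constants $\kappa_i>0$. Let $V_+$ be the cone spanned by the simple coroots, and define
\[
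\cE=\{h\in V: (h,h)=0\text{ and }wh\in V_+\text{ for all }w\in W\}
\quad\text{and}\quad
\cE_t=\{h\in\cE:\rho(h)=t\}.
\]
The intersection $\bigcap_w wV_+$ is the \defn{closed imaginary cone} of $W$ \cite[\S2.2]{DHR}, so $\cE$ is its isotropic part.

Starting from $h_0=h\in\cE$, we play the \defn{numbers game} of Mozes \cite{Mozes}. For $n\geq1$, let $i_n$ be the first index, in a fixed order on $I$, that maximizes $\alpha_i(h_{n-1})$. Put
\begin{equation}\label{game-eq}
x_n=\max\{0,\alpha_{i_n}(h_{n-1})\}\quad\text{and}\quad h_n=h_{n-1}-x_n\alpha_{i_n}^\vee.
\end{equation}
Each $h_n$ lies in $Wh\subseteq V_+$. Therefore $\sum_n x_n\leq\rho(h)$, and $h_n$ converges to some $h_\infty\in\cE$.

Consider the algebra whose generators $T_i$ satisfy the braid relations of $W$ and $T_i^2=\beta T_i$. It has the usual basis $\{T_w:w\in W\}$, and we allow infinite linear combinations. Define $\Phi^\beta_h:W\to\RR_{\geq0}$ by
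\begin{equation}\label{product-eq}
\sum_{w\in W}\Phi_h^\beta(w)T_w=\lim_{n\to\infty}\exp\Bigl(\sum_{i\in I}\omega_i(h_\infty)T_i\Bigr)\exp(x_nT_{i_n})\cdots\exp(x_2T_{i_2})\exp(x_1T_{i_1}).
\end{equation}
Here $\exp(xT_i)=1+\frac{e^{\beta x}-1}{\beta}T_i$, where the fraction means $x$ if $\beta=0$. The following is our main result.

\begin{theorem}\label{main-thm}
For every $\beta\geq0$, the map $h\mapsto\Phi_h^\beta$ is a bijection from $\cE$ to the set of $\beta$-positive specializations. One recovers $h$ from the values
\[
\Phi^\beta_h(s_i)=\tfrac1\beta\bigl(e^{\beta\omega_i(h)}-1\bigr)\quad\text{for }i\in I.
\]
\end{theorem}

In particular, a positive specialization is determined by its values on the finitely many Schubert divisors, although these classes usually do not generate the ring. The factors $\exp(x_nT_{i_n})$ in \eqref{product-eq} take the place of the parameters $a_n$ and $b_n$ in Theorem~\ref{et-thm}. The first factor takes the place of $\gamma$.

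\begin{example}
In finite type we have $\cE=\{0\}$. The other indecomposable cases include the following.
\begin{enumerate}
\item[(a)] In affine type, $\cE$ is the ray through the null coroot, and only the first factor of \eqref{product-eq} appears.
\item[(b)] If $I=\{1,2\}$ and $a_{12}=a_{21}=-(q+q^{-1})$ with $0<q<1$, then $\cE$ consists of two rays. For $h=\alpha_1^\vee+q\alpha_2^\vee$ we get $h_\infty=0$ and $x_n=(1-q^2)q^{n-1}$, and the indices $i_n$ are $1,2,1,2,\dots$.
\item[(c)] If $|I|\geq3$ and the form has signature $(|I|-1,1)$, then $\cE_1$ is the set of limit roots \cite[\S4]{DHR}. This is the limit set of $W$ as a hyperbolic reflection group \cite{HPR}. In type $E_{10}$ it is an $8$-sphere. When $|I|=4$ and $a_{ij}=-2$ for all $i\neq j$, it is the Apollonian gasket.
\end{enumerate}
\end{example}

The proof of Theorem~\ref{main-thm} has three parts. The products \eqref{product-eq} are specializations because they are limits of equivariant localizations. Next, we deduce from the Hodge index theorem that the Weyl group preserves positivity in cohomology. This replaces the removal of poles in the classical argument of \cite{ASW}, and it reduces the case $\beta=0$ to affine type. Finally, an estimate in positive characteristic lets us pass from cohomology to $K$-theory.

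Since $I$ is finite, Theorem~\ref{main-thm} does not contain the theorems about infinite Grassmannians quoted above. In fact we use Theorem~\ref{et-thm} in the affine case. We do not treat negative values of $\beta$.

\subsection{Applications to harmonic functions}

Let $M_0(v,u)$ be the coefficient of $\sigma_u$ in $(\sum_i\sigma_{s_i})\sigma_v$. These numbers are the edge multiplicities of the \defn{Bruhat graph} of $W$, as in \cite{LS}. Let $M_1(v,u)$ be the coefficient of $G_u$ in $(\prod_i(1+G_{s_i})-1)G_v$. These numbers define a \defn{filtered Bruhat graph}, analogous to the filtered Young graphs in \cite{Marberg,Yel}. Its vertices may have infinite out-degree.

Fix $t>0$ and let $f:W\to\RR_{\geq0}$ satisfy $f(1)=1$. We call $f$ \defn{$t$-harmonic} for $M_0$ if $M_0f=tf$, and $t$-harmonic for $M_1$ if $M_1f=(e^t-1)f$.

\begin{theorem}\label{harmonic-thm}
Let $\beta\in\{0,1\}$. The formula $f=\int_{\cE_t}\Phi_h^\beta\,d\mu(h)$ gives a bijection from the Borel probability measures $\mu$ on $\cE_t$ to the $t$-harmonic functions for $M_\beta$. In particular, the extreme $t$-harmonic functions are the maps $\Phi_h^\beta$ with $h\in\cE_t$.
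\end{theorem}

In Section~\ref{harmonic-sect} we also show that $\cE_1$ is the full Martin boundary of the Bruhat graph, and we extend the case $\beta=0$ of Theorem~\ref{main-thm} to partial flag varieties.

\section{Preliminaries}

This section collects the results that we need about Schubert calculus and graded graphs.

\subsection{Schubert classes}

A reference for the following facts is \cite[Ch.~11]{KumarBook}. Let $\cH=\bigoplus_w\RR\sigma_w$ be the cohomology ring of $X$, graded so that $\sigma_w$ has degree $\ell(w)$. Write $[\sigma_u]f$ for the coefficient of $\sigma_u$ in $f\in\cH$. We identify the degree one part of $\cH$ with $V^*$ by setting $\sigma_{s_i}=\omega_i$. The \defn{Chevalley formula} states that
\begin{equation}\label{chev-eq}
\textstyle \lambda\sigma_v=\sum_\theta\lambda(\theta^\vee)\sigma_{vs_\theta}\quad\text{for }\lambda\in V^*,
\end{equation}
where $\theta$ ranges over the positive real roots with $\ell(vs_\theta)=\ell(v)+1$.

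The \defn{divided difference operator} $\partial_i$ sends $\sigma_w$ to $\sigma_{ws_i}$ if $ws_i<w$, and to zero otherwise. The formula $s_if=f-\alpha_i\partial_if$ defines an action of $W$ on $\cH$ by ring automorphisms, extending the action on $V^*$. One has
\[
\partial_i(fg)=(\partial_if)g+(s_if)(\partial_ig).
\]
It follows that $\partial_i(\alpha_i\partial_if)=2\partial_if$, so $s_if=f$ if and only if $\partial_if=0$. The subring $\cH^i=\ker\partial_i$ is spanned by the classes $\sigma_v$ with $vs_i>v$.

We view a $0$-positive specialization $\varphi$ as an algebra morphism $\cH\to\RR$. Its \defn{parameter} is the vector $h\in V_+$ with $\varphi(\lambda)=\lambda(h)$ for all $\lambda\in V^*$. The class $\sum_i\kappa_i\omega_i\alpha_i\in\cH$ is $W$-invariant of positive degree, so it is killed by every $\partial_i$ and is zero. Applying $\varphi$ gives
\begin{equation}\label{iso-eq}
\textstyle (h,h)=\sum_i\kappa_i\omega_i(h)\alpha_i(h)=0.
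\end{equation}

\subsection{Richardson varieties}\label{rich-sect}

Let $X_u$ be the Schubert variety of dimension $\ell(u)$, and let $X^v$ be the opposite Schubert variety of codimension $\ell(v)$. The \defn{Richardson variety} $R=X^v_u=X^v\cap X_u$ is empty unless $v\leq u$. If $v\leq u$, then the following properties hold by \cite{Kumar,KS} and \cite[\S3]{BK}.
\begin{enumerate}
\item[(R1)] $R$ is an irreducible projective variety of dimension $\ell(u)-\ell(v)$. It is normal and Cohen--Macaulay with rational singularities, and $\chi(R,\cO_R)=1$. Its dualizing sheaf $\cK_R$ is isomorphic to an ideal sheaf.
\item[(R2)] The intersection $X^v\cap X_u$ is reduced and Tor-independent. Thus $\int_Rf=[\sigma_u](\sigma_vf)$ for $f\in\cH$. For any line bundle $\mathcal L$, the pairing of $[\mathcal L]\cO^v$ with $\cO_{X_u}$ is $\chi(R,\mathcal L)$.
\end{enumerate}
Let $L_i$ be the globally generated line bundle with first Chern class $\omega_i$. Then $1+G_{s_i}=[L_i^{-1}]$. We measure degrees using the very ample bundle $L=\bigotimes_iL_i$, whose first Chern class is $\rho$.

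We use the Hodge index theorem in the form of the \defn{Khovanskii--Teissier inequality} \cite[\S1.6]{Laz}. If $\omega$ and $\lambda$ are nef classes on an irreducible projective variety $Y$ of dimension $d\geq2$, then
\begin{equation}\label{kt-eq}
\textstyle\bigl(\int_Y\omega\lambda^{d-1}\bigr)^2\geq\int_Y\omega^2\lambda^{d-2}\cdot\int_Y\lambda^d.
\end{equation}
This inequality was applied to Schubert and Richardson varieties in \cite{ATZ,HMMS} to prove that their degree polynomials are Lorentzian.

\subsection{Localization}

Let $y\in\RR^I$ and let $j_1,\dots,j_n$ be a word in $I$. Set $b_0=0\in V$ and define
\begin{equation}\label{weights-eq}
\theta_k=y_{j_k}-\alpha_{j_k}(b_{k-1})\quad\text{and}\quad b_k=b_{k-1}+\theta_k\alpha_{j_k}^\vee.
\end{equation}
The \defn{weight} $\theta_k$ is obtained by expanding the root $s_{j_1}\cdots s_{j_{k-1}}\alpha_{j_k}$ in the simple roots and substituting $y_i$ for $\alpha_i$. If the word is not reduced, then two of these roots are negatives of each other. Hence a word whose weights are all positive is reduced.

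\begin{proposition}[\cite{AJS,Billey,Graham,Willems}]\label{loc-prop}
Fix $\beta\geq0$. There are entire functions $c_{uv}^w(y)$, whose values at $y=0$ are the coefficients in \eqref{mult-eq}, with the following property. If $j_1,\dots,j_n$ is a reduced word and
\[
\textstyle\exp(\theta_1T_{j_1})\cdots\exp(\theta_nT_{j_n})=\sum_w\xi(w)T_w,
\]
then $\xi(u)\xi(v)=\sum_wc_{uv}^w(y)\xi(w)$ for all $u,v\in W$.
\end{proposition}

Here $\xi(w)$ is the restriction of an equivariant Schubert class to the fixed point $s_{j_1}\cdots s_{j_n}$, and the $c_{uv}^w(y)$ are the equivariant structure constants. For $\beta=0$, one evaluates the simple roots at $y$. For $\beta>0$, one uses the class $\beta^{-\ell(w)}G_w$ and evaluates $e^{-\alpha_i}$ at $e^{\beta y_i}$. The idea of encoding Schubert classes by such products goes back to \cite{FK,FS}.

\subsection{Multiplicative graphs}

Let $(\mathcal A,\lambda)$ be either $(\cH,\rho)$ or $(\cH^i,\rho-\omega_i)$. In both cases $\lambda$ is ample on the relevant flag variety, so $[\sigma_u]\lambda^{\ell(u)}>0$ for every Schubert class $\sigma_u\in\mathcal A$. The \defn{Martin kernel} of such a class is given on homogeneous elements $f\in\mathcal A$ of degree $k\leq\ell(u)$ by
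\[
K_u(f)=\frac{[\sigma_u](f\lambda^{\ell(u)-k})}{[\sigma_u]\lambda^{\ell(u)}}.
\]
Consider the compact convex set of linear maps $F:\mathcal A\to\RR$ that are nonnegative on Schubert classes and satisfy $F(1)=1$ and $F(\lambda f)=F(f)$ for all $f$. The next statement combines the ring theorem and the ergodic theorem of Kerov and Vershik.

\begin{theorem}[{See \cite{BO,GO,KOO}}]\label{kv-thm}
The extreme points of this set are its multiplicative elements, and every element is the average of a probability measure on the extreme points. For each extreme point $F$, there are Schubert classes $\sigma_{u_n}\in\mathcal A$ with $\ell(u_n)=n$ such that $K_{u_n}(f)\to F(f)$ for all $f\in\mathcal A$.
\end{theorem}

\section{Positive Schubert specializations}

We construct the specializations $\Phi^\beta_h$ in Section~\ref{product-sect}. The next four subsections show that there are no others, first in cohomology and then in $K$-theory. The key steps are Theorem~\ref{reflection-thm} and Proposition~\ref{sandwich-prop}.

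\subsection{Product formulas}\label{product-sect}

Fix $h\in\cE$, and define $i_n$, $x_n$, and $h_n$ by \eqref{game-eq}. Let $J=\{j\in I:\omega_j(h_\infty)>0\}$.

\begin{lemma}\label{game-lem}
Every connected component of $J$ has affine type. For $j\in J$ we have $\alpha_j(h_\infty)=0$, and $\alpha_j(h_n)=0$ for all sufficiently large $n$.
\end{lemma}

\begin{proof}
As $x_n\to0$, we have $\alpha_i(h_\infty)\leq0$ for all $i$. Since $0=(h_\infty,h_\infty)=\sum_i\kappa_i\omega_i(h_\infty)\alpha_i(h_\infty)$, it follows that $\alpha_j(h_\infty)=0$ for $j\in J$. By \cite[Ch.~4]{Kac}, each component of $J$ is then affine. Moreover, the form is positive semidefinite on the span of the coroots of each component, with a one-dimensional radical.

If $i\notin J$ is adjacent to $J$, then $\alpha_i(h_\infty)<0$. So the coordinate $\omega_i(h_n)$ changes only finitely often, and it is eventually equal to $\omega_i(h_\infty)=0$. For large $n$ we may therefore write $h_n=h_n'+h_n''$, where $h'_n$ is supported on $J$ and $h''_n$ is supported on nodes that are neither in $J$ nor adjacent to it. Each later step either fixes $h_n'$ or reflects it, so $(h_n',h_n')=(h_\infty,h_\infty)=0$. Semidefiniteness now gives $\alpha_j(h_n)=\alpha_j(h'_n)=0$ for $j\in J$.
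\end{proof}

A \defn{monotone path} of length $t$ is a map $\pi:[0,t]\to V_+$ with $\rho(\pi(s))=s$ whose coordinates $\pi_i=\omega_i\circ\pi$ are weakly increasing. To compare paths of different lengths, we hold each one constant after its final time. For a word $\bj=(j_1,\dots,j_k)$ in $I$, let
\[
S_\pi(\bj)=\int_{0<r_1<\dots<r_k<t}d\pi_{j_1}(r_1)\cdots d\pi_{j_k}(r_k).
\]
The sum of these numbers over all words of length $k$ is $t^k/k!$. If monotone paths converge uniformly, then their derivatives converge weak-$*$ in $L^\infty$, so each $S_\pi(\bj)$ converges.

Call $\bj$ a \defn{Hecke word} for $w$ if $T_{j_1}\cdots T_{j_k}=T_w$ when $\beta=1$. Define
\[
\textstyle\Phi_\pi^\beta(w;z)=\sum_{\bj}\beta^{k-\ell(w)}z^kS_\pi(\bj),
\]
where $\bj$ ranges over the Hecke words for $w$ and $k$ is the length of $\bj$. Then $\sum_w\Phi^\beta_\pi(w;z)T_w$ is the ordered exponential of $z\sum_iT_i\,d\pi_i$, so concatenating paths multiplies these sums.

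Let $\pi^h$ be the polygonal path through $0,h_\infty,\dots,h_2,h_1,h_0$. It has length $\rho(h)$, and the preceding remarks show that the limit in \eqref{product-eq} exists and equals $\sum_w\Phi^\beta_{\pi^h}(w;1)T_w$. The Hecke words for $s_i$ use only the letter $i$, which gives the formula for $\Phi_h^\beta(s_i)$ in Theorem~\ref{main-thm}. Hence $h\mapsto\Phi^\beta_h$ is injective. This map is also Borel measurable, since each $i_n$ and $x_n$ is a Borel function of $h$.

\begin{proposition}\label{exist-prop}
For all $\beta\geq0$ and $h\in\cE$, the map $\Phi_h^\beta$ is a $\beta$-positive specialization.
\end{proposition}

\begin{proof}
If all weights in \eqref{weights-eq} are positive, call the polygonal path through $b_0,\dots,b_n$ a \defn{localization path} for $y$. Suppose that $\pi$ is a uniform limit of localization paths for vectors $y\to0$. Apply Proposition~\ref{loc-prop} with $zy$ in place of $y$, and compare the coefficients of $z^k$. Only the finitely many $w$ with $\ell(w)\leq k$ contribute, so we may pass to the limit. We find that $\Phi_\pi^\beta(\,\cdot\,;z)$ satisfies \eqref{mult-eq} as an identity of formal power series. All coefficients are nonnegative, so the identity remains true at $z=1$.

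It remains to approximate $\pi^h$. Write $h_\infty=\sum_C\delta_C$, where $C$ ranges over the components of $J$ and $\delta_C$ is supported on $C$. The elements $\sum_i\omega_i(\delta_C)T_i$ commute. We may therefore replace the first segment of $\pi^h$ by the concatenation of the segments $[0,\delta_C]$.

Fix a component $C$. Choose a reduced word of length $N$ in the infinite group $W_C$, and set $y_j=\epsilon$ for $j\in C$. Each weight is $\epsilon$ times the height of a positive root. Choose $\epsilon$ so that $\rho(b_N)=\rho(\delta_C)$; then $\epsilon\leq\rho(\delta_C)/N$. By \eqref{weights-eq},
\[
(b_k,b_k)-(b_{k-1},b_{k-1})=2\kappa_{j_k}\theta_k\bigl(\alpha_{j_k}(b_{k-1})+\theta_k\bigr)=2\epsilon\kappa_{j_k}\theta_k.
\]
Hence $(b_k,b_k)=O(\epsilon)$ uniformly in $k$, and every $b_k$ lies within $O(\sqrt\epsilon)$ of the radical $\RR\delta_C$. So this localization path converges uniformly to the segment $[0,\delta_C]$ as $N\to\infty$.

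Now take $n$ large enough that $\alpha_j(h_n)=0$ for all $j\in J$. Set $y_i=\alpha_i(h_\infty-h_n)$ for $i\notin J$, and define $y_j$ for $j\in J$ as above. As $N\to\infty$, each $y_i$ tends to $\alpha_i(h_\infty-h_n)$. Concatenate the words for the components $C$, and then append $i_n,\dots,i_2,i_1$, omitting any $i_k$ with $x_k=0$. By descending induction on $k$, the weight of the letter $i_k$ tends to
\[
\alpha_{i_k}(h_\infty-h_n)-\alpha_{i_k}(h_\infty+h_k-h_n)=-\alpha_{i_k}(h_k)=x_k>0.
\]
Thus for large $N$ we have a localization path. Its limit is $\pi^h$ with the piece from $h_\infty$ to $h_n$ cut out. That piece and the numbers $\alpha_i(h_\infty-h_n)$ tend to zero as $n\to\infty$, so a diagonal sequence gives the required approximation.
\end{proof}

\begin{lemma}\label{poisson-lem}
For all $h\in\cE$ and $w\in W$ we have $\Phi_h^1(w)\leq e^{\rho(h)}\Phi^0_h(w)$.
\end{lemma}

\begin{proof}
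Let $\pi=\pi^h$ and $t=\rho(h)$. Take independent Poisson processes on $[0,t]$ with intensities $d\pi_i$, and read their labels $i$ from left to right to get a random word. This word equals $\bj$ with probability $e^{-t}S_\pi(\bj)$. The expected number of occurrences of $\bj$ as a subword is $S_\pi(\bj)$. The lemma follows since every Hecke word for $w$ contains a reduced word for $w$.
\end{proof}

\subsection{Reflections}

The class $s_i\sigma_w$ usually has Schubert coefficients of both signs. Nevertheless, the following holds.

\begin{theorem}\label{reflection-thm}
If $\varphi$ is a $0$-positive specialization and $i\in I$, then so is $\varphi\circ s_i$.
\end{theorem}

\begin{proof}
Let $h$ be the parameter of $\varphi$. Since $\varphi\circ s_i=\varphi-\alpha_i(h)\,\varphi\circ\partial_i$, we may assume that $\alpha_i(h)>0$. We only need to consider classes $\sigma_w$ with $v=ws_i<w$. Put
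\[
a=\varphi(\sigma_w)\quad\text{and}\quad b=\varphi(s_i\sigma_w)=a-\alpha_i(h)\varphi(\sigma_v).
\]
Suppose that $b<0$. Then $\varphi(\sigma_v)>0$. The class $\partial_i(\sigma_w^2)=\sigma_v(\sigma_w+s_i\sigma_w)$ is a nonnegative combination of Schubert classes, so $a+b\geq0$. Hence $a>0$ and $ab<0$. We will obtain a contradiction by showing that $ab\geq0$.

Let $\lambda=\rho-\omega_i$. By \eqref{iso-eq}, the nonzero vector $h$ is not a multiple of $\alpha_i^\vee$, so $\lambda(h)>0$. After rescaling $\varphi$ using the grading, we may assume that $\lambda(h)=1$. Theorem~\ref{kv-thm} then gives elements $u_n<u_ns_i$ with $\ell(u_n)=n$ whose Martin kernels for $(\cH^i,\lambda)$ converge to $\varphi$ on $\cH^i$.

Let $f_k=\partial_i(\sigma_w\omega_i^k)\in\cH^i$ for $k=0,1,2$. Fix $u=u_n$ with $d=n-\ell(v)\geq2$. The Richardson variety $Y=X^w_{us_i}$ is either empty or irreducible of dimension $d$. Since $\partial_i$ commutes with multiplication by $\lambda$, property (R2) gives
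\[
\textstyle\int_Y\omega_i^k\lambda^{d-k}=[\sigma_{us_i}](\sigma_w\omega_i^k\lambda^{d-k})=[\sigma_u](f_k\lambda^{d-k})=K_u(f_k)\cdot[\sigma_u]\lambda^n.
\]
Both $\omega_i$ and $\lambda$ are nef, so \eqref{kt-eq} implies that $K_u(f_1)^2\geq K_u(f_0)K_u(f_2)$. Letting $n\to\infty$, we get
\[
\varphi(f_1)^2\geq\varphi(f_0)\varphi(f_2).
\]
Now set $x=\omega_i(h)$ and $x'=\omega_i(s_ih)=x-\alpha_i(h)$. The identity $\alpha_i\partial_if=f-s_if$ shows that $\varphi(f_k)=(ax^k-bx'^k)/(x-x')$. Therefore
\[
0\leq\varphi(f_1)^2-\varphi(f_0)\varphi(f_2)=\frac{(ax-bx')^2-(a-b)(ax^2-bx'^2)}{(x-x')^2}=ab.\qedhere
\]
\end{proof}

The parameter of $\varphi\circ s_i$ is $s_ih$. Combining the theorem with \eqref{iso-eq} gives:

\begin{corollary}\label{param-cor}
The parameter of every $0$-positive specialization belongs to $\cE$.
\end{corollary}

\subsection{Cohomological specializations}

The numbers game reduces the classification to affine type, which we treat first.

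\begin{lemma}\label{affine-lem}
If $(a_{ij})$ is indecomposable of affine type, then a $0$-positive specialization is determined by its parameter.
\end{lemma}

\begin{proof}
Suppose that $(t_ia_{ij}/t_j)$ is another generalized Cartan matrix, where all $t_i>0$. Passing to this matrix amounts to dividing each $\alpha_i$ by $t_i$. By the localization formula, this divides $\sigma_w$ by $t_{j_1}\cdots t_{j_n}$, where $j_1,\dots,j_n$ is any reduced word for $w$. The product is independent of the word, as $t_i=t_j$ whenever $a_{ij}=a_{ji}=-1$. Every twisted affine diagram is a tree with the same Coxeter graph as an untwisted one, so the two matrices are related in this way. We may thus assume that the type is untwisted.

Let $C$ be the corresponding simply connected compact simple group. We use the following standard facts; see \cite{Bott,PS} and \cite[Ch.~13]{KumarBook}.
\begin{enumerate}
\item[(a)] $X$ is a bundle over the affine Grassmannian $\Gr\simeq\Omega C$ whose fiber is the flag variety of $C$. By the Leray--Hirsch theorem, $\cH$ is generated by $V^*$ and $H^*(\Gr;\RR)$.
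\item[(b)] The ring $H^*(\Omega C;\RR)$ is generated by the images of the double suspension maps
\[
\tau:H^{2k+2}(BC;\RR)\to H^{2k}(\Omega C;\RR).
\]
These maps kill products, so they vanish for large $k$. Their domains are spanned by the Chern character components $\ch_{k+1}(E)$ of the representations $E$ of $C$.
\item[(c)] Each such $E$ induces an algebraic map from $\Gr$ to the infinite Grassmannian, whose cohomology is $\Sym$. By Bott periodicity, the pullback of $p_k$ is a nonzero multiple of $\tau(\ch_{k+1}(E))$.
\end{enumerate}
Let $\varphi$ be a $0$-positive specialization, and fix $E$. Each Schubert variety $X_u$ maps to a finite-dimensional Grassmannian. By Kleiman transversality, every Schur function therefore pulls back to a nonnegative combination of the classes $\sigma_u$. So $\varphi$ induces a specialization of $\Sym$ to which Theorem~\ref{et-thm} applies.

This specialization kills $p_k$ for large $k$ by (b) and (c). Taking $k$ odd shows that all $a_n$ and $b_n$ are zero, so it kills $p_k$ for all $k\geq2$. Since $E$ was arbitrary, $\varphi$ vanishes on the image of $\tau$ for all $k\geq2$. The remaining generators of $\cH$ lie in $V^*$.
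\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm} when $\beta=0$]
By Proposition~\ref{exist-prop} and Corollary~\ref{param-cor}, it is enough to show that a $0$-positive specialization $\varphi$ is determined by its parameter $h\in\cE$.

Let $\varphi_0=\varphi$. Set $\varphi_n=\varphi_{n-1}\circ s_{i_n}$ if $x_n>0$, and set $\varphi_n=\varphi_{n-1}$ otherwise. By Theorem~\ref{reflection-thm}, each $\varphi_n$ is a $0$-positive specialization, and its parameter is $h_n$. We have $\varphi_{n-1}=\varphi_n+x_n\,\varphi_n\circ\partial_{i_n}$, and hence
\begin{equation}\label{peel-eq}
\textstyle\sum_w\varphi(w)T_w=\bigl(\sum_w\varphi_n(w)T_w\bigr)(1+x_nT_{i_n})\cdots(1+x_1T_{i_1}).
\end{equation}
The values $\varphi_n(w)$ are nonnegative and weakly decreasing in $n$. They converge to a $0$-positive specialization $\varphi_\infty$ with parameter $h_\infty$. Letting $n\to\infty$ in \eqref{peel-eq} shows that $\varphi$ is determined by $h$ and $\varphi_\infty$.

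Define $J$ as in Lemma~\ref{game-lem}. If $w\notin W_J$, then $w\geq s_i$ for some $i\notin J$. By \eqref{chev-eq}, the class $\sigma_w$ then appears in $\omega_i\rho^{\ell(w)-1}$. As $\varphi_\infty(\omega_i)=0$, we get $\varphi_\infty(w)=0$. Thus $\varphi_\infty$ factors through the cohomology of the flag variety of type $J$. This ring is the tensor product of the rings for the components of $J$, which are all affine. By Lemma~\ref{affine-lem}, $\varphi_\infty$ is determined by $h_\infty$.
\end{proof}

The parameter map is a continuous bijection from the compact set of $0$-positive specializations with $\varphi(\rho)=t$ to $\cE_t$, so it is a homeomorphism. Also, $\Phi^0_{th}(w)=t^{\ell(w)}\Phi^0_h(w)$. Theorem~\ref{kv-thm} now yields:

\begin{corollary}\label{mix-cor}
Every $t$-harmonic function for $M_0$ equals $\int_{\cE_t}\Phi_h^0\,d\mu(h)$ for some probability measure $\mu$.
\end{corollary}

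\subsection{Hilbert functions}

We compare cohomology with $K$-theory using two families of matrices indexed by $W$. Let
\[
D(s)=\exp(sM_0)\text{ for real }s\geq0
\quad\text{and}\quad
P(N)=(1+M_1)^N\text{ for integers }N\geq0.
\]
Both matrices have nonnegative entries, which vanish in position $(v,u)$ unless $v\leq u$. If $R=X^v_u$ has dimension $d$, then $D_{v,u}(s)=\deg(R)s^d/d!$. The entry $P_{v,u}(N)$ is the coefficient of $G_u$ in $[L^{-N}]G_v$.

The next lemma rests on a property of the Steinberg module that goes back to Andersen \cite{Andersen} and Haboush \cite{Haboush}. We prove the version that we need by a leading term calculation of the kind used for Frobenius splittings in \cite{Knutson}.

\begin{lemma}\label{frob-lem}
Let $v\leq u$ and $R=X^v_u$. Then
\[
\dim H^0(R,L^N)\leq D_{v,u}(N+1)\text{ for }N\geq0
\quad\text{and}\quad
\dim H^0(R,\cK_R\otimes L^N)\geq D_{v,u}(N-1)\text{ for }N\geq2.
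\]
\end{lemma}

\begin{proof}
Let $d=\dim R$, which we may assume is positive. Choose a reduced word $j_1,\dots,j_n$ for $u$. Let $e_j$ be the Chevalley generators, let $\dot s_j$ be the usual lifts of the simple reflections, and put $\dot u=\dot s_{j_1}\cdots\dot s_{j_n}$. The elements
\[
g(t)=\exp(t_1e_{j_1})\dot s_{j_1}\cdots\exp(t_ne_{j_n})\dot s_{j_n}\dot u^{-1}
\]
form a unipotent group $U$ with coordinates $t_1,\dots,t_n$. This group acts simply transitively on the open cell of $X_u$. Heights of roots give a grading of $\mathbb C[U]$ in which each $t_k$ has positive degree and the Lie algebra of $U$ strictly lowers degrees.

Let $\bv$ be a highest weight vector in the integrable module of highest weight $\rho$. Let $Z\subset\mathbb C[U]$ be the space of matrix coefficients $\langle\eta,g(t)\dot u\bv\rangle$. It is stable under left translation, and its elements are global sections of $L$ written in a trivialization over the open cell.

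Let $\bv^*$ be the weight functional dual to $\bv$. As $\rho(\alpha_j^\vee)=1$, every vector $\zeta$ in the module satisfies
\[
\langle\bv^*,\exp(te_j)\dot s_j\zeta\rangle=\langle\bv^*,\dot s_j\zeta\rangle\pm t\langle\bv^*,\zeta\rangle.
\]
By induction, the homogeneous element $f=\langle\bv^*,g(t)\dot u\bv\rangle\in Z$ has lexicographically leading term $\pm t_1\cdots t_n$.

Fix $N$. Spread all of these data out over a finitely generated ring, and pass to a general geometric fiber over a field $\Bbbk$ of large characteristic $p$. Then $R$ remains integral and Cohen--Macaulay. The two dimensions in the lemma and the Hilbert polynomials of $\cO_R$ and $\cK_R$ are unchanged, and Serre vanishing holds uniformly in $p$.

The coordinate ring $\Bbbk[t]/(t_1^p,\dots,t_n^p)$ of the Frobenius kernel of $U$ is free of rank one over the restricted enveloping algebra of $U$ \cite[I.8--I.9]{Jantzen}. This algebra is local, so the radical of the module has codimension one. The radical cannot contain the unique monomial $(t_1\cdots t_n)^{p-1}$ of top degree, so this monomial generates the module. It is also the image of $\pm f^{p-1}$. Thus the $U$-stable space spanned by products of $p-1$ elements of $Z$ surjects onto $\Bbbk[t]/(t_1^p,\dots,t_n^p)$.

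Translating by $U$, we see that the sections of $L^{p-1}$ surject onto $\cO_x/\mathfrak m_x^{[p]}$ at every closed point $x$ of the open cell. This property passes to the subvariety $R$, which meets the open cell. Let $F$ be the Frobenius morphism of $R$. At a smooth point $x\in R$, the quotient $\cO_{R,x}/\mathfrak m_x^{[p]}$ is the fiber of $F_*L^{p-1}$ and has dimension $p^d$. We obtain a map
\[
\cO_R^{\oplus p^d}\to F_*L^{p-1}
\quad\text{and, by duality, a map}\quad
F_*(\cK_R\otimes L^{1-p})\to\cK_R^{\oplus p^d}.
\]
Both maps are generically isomorphisms and have torsion-free sources, so both are injective. Tensoring with $L^N$ and taking sections gives
\begin{align*}
p^d\dim H^0(R,L^N)&\leq\dim H^0(R,L^{p(N+1)-1}),\\
p^d\dim H^0(R,\cK_R\otimes L^N)&\geq\dim H^0(R,\cK_R\otimes L^{p(N-1)+1}).
\end{align*}
Now divide by $p^d$ and let $p\to\infty$. The Hilbert polynomials of $\cO_R$ and $\cK_R$ both have leading coefficient $\deg(R)/d!$, so the lemma follows.
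\end{proof}

\begin{proposition}\label{sandwich-prop}
For all integers $N\geq2$ we have $D(N-1)\leq P(N)\leq D(N+2)$ entrywise.
\end{proposition}

\begin{proof}
For $v\leq u$ and $R=X^v_u$, let $Q_{v,u}=\dim H^0(R,\cK_R\otimes L^N)$. By (R1), Serre duality and Kodaira vanishing apply to $R$, and they give $Q_{v,u}=(-1)^{\dim R}\chi(R,L^{-N})$. The pairing of $\cO^w$ with $\cO_{X_u}$ is $1$ if $w\leq u$ and $0$ otherwise. Pairing $[L^{-N}]\cO^v$ with $\cO_{X_u}$ and using (R2) therefore gives
\[
\textstyle Q_{v,u}=\sum_{v\leq w\leq u}(-1)^{\ell(u)-\ell(w)}P_{v,w}(N).
\]
M\"obius inversion in the Bruhat order \cite{Verma} turns this into $P_{v,u}(N)=\sum_{v\leq w\leq u}Q_{v,w}$. Keeping only the term $w=u$ and applying Lemma~\ref{frob-lem} proves the lower bound.

Since $\cK_R$ embeds in $\cO_R$, the same lemma gives $Q_{v,w}\leq D_{v,w}(N+1)$. Its case $N=0$ shows that $D_{w,u}(1)\geq1$ whenever $w\leq u$. Hence
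\[
\textstyle P_{v,u}(N)\leq\sum_{v\leq w\leq u}D_{v,w}(N+1)D_{w,u}(1)=D_{v,u}(N+2).\qedhere
\]
\end{proof}

\subsection{\texorpdfstring{$K$}{K}-theoretic specializations}

Any map $f:W\to\RR_{\geq0}$ extends to possibly infinite nonnegative combinations of the classes $G_w$, with values in $[0,\infty]$. If $f$ is a $1$-positive specialization, then this extension is multiplicative by Tonelli's theorem. In that case we have
\begin{equation}\label{eigen-eq}
P(1)f=e^tf,
\end{equation}
where $e^t=\prod_i(1+f(s_i))$. For $f=\Phi^1_h$ we get $t=\rho(h)$.

Any nonnegative solution of \eqref{eigen-eq} satisfies $P(N)f=e^{Nt}f$ for all $N$. Since $P_{1,u}(2)\geq D_{1,u}(1)\geq1$, it follows that
\begin{equation}\label{bound-eq}
\textstyle\sum_{u\in W}f(u)\leq e^{2t}f(1).
\end{equation}

\begin{proposition}\label{kmix-prop}
Every $t$-harmonic function $f$ for $M_1$ equals $\int_{\cE_t}\Phi_h^1\,d\mu(h)$ for some probability measure $\mu$.
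\end{proposition}

\begin{proof}
For real $s\geq4$, let $F_s=e^{-st}D(s)f$. If $N=\lfloor s\rfloor$, then Proposition~\ref{sandwich-prop} gives
\[
P(N-2)\leq D(s)\leq P(N+2),
\quad\text{and so}\quad
e^{-3t}f\leq F_s\leq e^{2t}f.
\]
Each entry of $D(s)f$ is a convergent power series in $s$, and each row of $M_0$ has finitely many nonzero entries. Hence $\frac{d}{ds}F_s=(M_0-t)F_s$.

Let $F$ be a pointwise subsequential limit of the averages $\frac1r\int_4^{4+r}F_s\,ds$ as $r\to\infty$. Since $F_s(w)$ is bounded in $s$ for each $w$, we have $M_0F=tF$. Also $F\leq e^{2t}f$ and $F(1)\geq e^{-3t}$. By Corollary~\ref{mix-cor} and Lemma~\ref{poisson-lem}, there is a probability measure $\mu_0$ on $\cE_t$ with
\[
f\geq e^{-2t}F\geq e^{-5t}\int\Phi_h^0\,d\mu_0(h)\geq e^{-6t}\int\Phi_h^1\,d\mu_0(h).
\]
The difference between $f$ and the last expression is $1-e^{-6t}$ times another $t$-harmonic function for $M_1$. We can therefore repeat the argument to get measures $\mu_1,\mu_2,\dots$. The remainder after $k$ steps takes the value $(1-e^{-6t})^k$ at the identity, so it tends to zero by \eqref{bound-eq}. Thus $\mu=\sum_{k\geq0}e^{-6t}(1-e^{-6t})^k\mu_k$ has the desired property.
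\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm} when $\beta>0$]
A map $\varphi$ is a $\beta$-positive specialization if and only if $w\mapsto\beta^{\ell(w)}\varphi(w)$ is a $1$-positive specialization. Moreover, $\beta^{\ell(w)}\Phi_h^\beta(w)=\Phi^1_{\beta h}(w)$. So we may assume that $\beta=1$, and by Section~\ref{product-sect} only surjectivity remains to be shown.

Let $\varphi$ be a $1$-positive specialization, and define $t\geq0$ as in \eqref{eigen-eq}. If $t=0$, then \eqref{bound-eq} shows that $\varphi=\Phi^1_0$. Otherwise $\varphi=\int\Phi^1_h\,d\mu(h)$ by Proposition~\ref{kmix-prop}. For each $i\in I$ we then have
\[
\int\Phi_h^1(s_i)^2\,d\mu(h)=\sum_wc_{s_is_i}^w\varphi(w)=\varphi(s_i)^2=\Bigl(\int\Phi^1_h(s_i)\,d\mu(h)\Bigr)^2.
\]
Hence each function $\Phi_h^1(s_i)=e^{\omega_i(h)}-1$ is constant almost everywhere, and $\mu$ is a point mass.
\end{proof}

\subsection{Harmonic functions}\label{harmonic-sect}

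We finish with the applications announced in the introduction.

\begin{proof}[Proof of Theorem~\ref{harmonic-thm}]
Each $\Phi_h^\beta$ with $h\in\cE_t$ is $t$-harmonic for $M_\beta$, and so is every average of these maps. By Corollary~\ref{mix-cor} and Proposition~\ref{kmix-prop}, every $t$-harmonic function $f$ is such an average.

To prove uniqueness, expand a monomial in the Schubert divisor classes in the Schubert basis and apply $f$. The result is the $\mu$-integral of the same monomial in the functions $h\mapsto\Phi^\beta_h(s_i)$. These functions are continuous and separate the points of the compact set $\cE_t$. By the Stone--Weierstrass theorem, $f$ determines $\mu$.
\end{proof}

The Martin kernel for $(\cH,\rho)$ is $K_u(\sigma_v)=\deg X^v_u/\deg X_u$. The following corollary describes all of its limits, in the manner of Vershik and Kerov's theorem \cite{VK} for Young's lattice. Let $h(u)=\sum_iK_u(\omega_i)\alpha_i^\vee$.

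\begin{corollary}
Suppose $u_n\in W$ and $\ell(u_n)\to\infty$. Then every limit point of $h(u_n)$ lies in $\cE_1$. If $h(u_n)\to h$, then
\[
\lim_{n\to\infty}\frac{\deg X^v_{u_n}}{\deg X_{u_n}}=\Phi^0_h(v)\quad\text{for all }v\in W.
\]
Every $h\in\cE_1$ occurs in this way, so $\cE_1$ is the Martin boundary of the Bruhat graph.
\end{corollary}

\begin{proof}
We have $0\leq K_u(\sigma_v)\leq K_u(\rho^{\ell(v)})=1$. Any subsequential limit of $K_{u_n}$ is $1$-harmonic for $M_0$, so it equals $\int\Phi^0_h\,d\mu(h)$ for some $\mu$. Applying \eqref{kt-eq} to $X_u$ gives $K_u(\omega_i)^2\geq K_u(\omega_i^2)$. Thus each coordinate $\omega_i$ has variance zero under $\mu$, and $\mu$ is a point mass. This proves the first two claims. The last claim follows from Theorem~\ref{kv-thm}.
\end{proof}

Finally, let $J\subseteq I$ be a subset for which $W_J$ is finite. The cohomology of the corresponding partial flag variety is the ring $\cH^J$ of $W_J$-invariants in $\cH$. It is spanned by the classes $\sigma_v$ for which $v$ is minimal in $vW_J$.

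\begin{corollary}
Restricting $\Phi_h^0$ to $\cH^J$ gives a bijection from $\cE/W_J$ to the set of specializations of $\cH^J$ that are nonnegative on Schubert classes.
\end{corollary}

\begin{proof}
As $W_J$ is finite, two specializations of $\cH$ agree on $\cH^J$ if and only if they differ by an element of $W_J$. Since $\Phi^0_h\circ s_i=\Phi^0_{s_ih}$, the map is well-defined and injective.

Let $\psi$ be a positive specialization of $\cH^J$, and let $\lambda=\sum_{i\notin J}\omega_i$. If $\psi(\lambda)=0$, then $\psi$ is the restriction of $\Phi^0_0$. Assume that $\psi(\lambda)>0$. Let $\partial_J:\cH\to\cH^J$ be the divided difference operator for the longest element of $W_J$, whose length we denote by $m$. Put $\tau=\psi\circ\partial_J$. This functional is nonnegative on Schubert classes, and $\tau(fg)=\psi(f)\tau(g)$ for $f\in\cH^J$ and $g\in\cH$. In particular $\tau(\rho^{m+n})\geq\tau(\rho^m)\psi(\lambda)^n>0$.

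Since $\rho$ is integral over $\cH^J$, the series $S(z)=\sum_n\tau(\rho^n)z^n$ is rational. It has nonnegative coefficients and a finite radius of convergence $1/t$, so $S(z)\to\infty$ as $z\uparrow1/t$. Let $F$ be a subsequential limit of the functionals
\[
\textstyle f\mapsto S(z)^{-1}\sum_n\tau(f\rho^n)z^n.
\]
Such a limit exists because $\rho^{\ell(v)}-\sigma_v$ is a nonnegative combination of Schubert classes for each $v$. Then $F$ is $t$-harmonic for $M_0$ and restricts to $\psi$. Write $F=\int\Phi_h^0\,d\mu(h)$. For $f\in\cH^J$ we have $F(f^2)=F(f)^2$, so $\Phi_h^0(f)=\psi(f)$ for almost every $h$. As $\cH^J$ has a countable basis, some $\Phi^0_h$ restricts to $\psi$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ASW} M. Aissen, I. J. Schoenberg, and A. M. Whitney, On the generating functions of totally positive sequences I, \emph{J. Analyse Math.} 2 (1952).

\bibitem{ATZ} S. An, K. Tung, and Y. Zhang, Postnikov--Stanley polynomials are Lorentzian, arXiv:2412.02051.

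\bibitem{Andersen} H. H. Andersen, The Frobenius morphism on the cohomology of homogeneous vector bundles on $G/B$, \emph{Ann. of Math.} 112 (1980).

\bibitem{AJS} H. H. Andersen, J. C. Jantzen, and W. Soergel, Representations of quantum groups at a $p$th root of unity and of semisimple groups in characteristic $p$: independence of $p$, \emph{Ast\'erisque} 220 (1994).

\bibitem{BK} S. Baldwin and S. Kumar, Positivity in $T$-equivariant $K$-theory of flag varieties associated to Kac--Moody groups II, \emph{Represent. Theory} 21 (2017).

\bibitem{Billey} S. Billey, Kostant polynomials and the cohomology ring for $G/B$, \emph{Duke Math. J.} 96 (1999).

\bibitem{BO} A. Borodin and G. Olshanski, \emph{Representations of the Infinite Symmetric Group}, Cambridge Univ. Press, 2017.

\bibitem{Bott} R. Bott, The space of loops on a Lie group, \emph{Michigan Math. J.} 5 (1958).

\bibitem{DHR} M. Dyer, C. Hohlweg, and V. Ripoll, Imaginary cones and limit roots of infinite Coxeter groups, \emph{Math. Z.} 284 (2016).

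\bibitem{Edrei} A. Edrei, On the generating functions of totally positive sequences II, \emph{J. Analyse Math.} 2 (1952).

\bibitem{FK} S. Fomin and A. N. Kirillov, Grothendieck polynomials and the Yang--Baxter equation, \emph{Proceedings of FPSAC} (1994).

\bibitem{FS} S. Fomin and R. P. Stanley, Schubert polynomials and the nil-Coxeter algebra, \emph{Adv. Math.} 103 (1994).

\bibitem{GO} A. Gnedin and G. Olshanski, Coherent permutations with descent statistic and the boundary problem for the graph of zigzag diagrams, \emph{Int. Math. Res. Not.} (2006).

\bibitem{Graham} W. Graham, Equivariant $K$-theory and Schubert varieties, preprint (2002).

\bibitem{GY} A. Gunna and D. Yeliussizov, Inhomogeneous $q$-Whittaker polynomials II: ring theorem and positive specializations, arXiv:2605.13432.

\bibitem{Haboush} W. J. Haboush, A short proof of the Kempf vanishing theorem, \emph{Invent. Math.} 56 (1980).

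\bibitem{HPR} C. Hohlweg, J.-P. Pr\'eaux, and V. Ripoll, On the limit set of root systems of Coxeter groups acting on Lorentzian spaces, arXiv:1305.0052.

\bibitem{HMMS} J. Huh, J. P. Matherne, K. M\'esz\'aros, and A. St.~Dizier, Logarithmic concavity of Schur and related polynomials, \emph{Trans. Amer. Math. Soc.} 375 (2022).

\bibitem{Jantzen} J. C. Jantzen, \emph{Representations of Algebraic Groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem{Kac} V. G. Kac, \emph{Infinite Dimensional Lie Algebras}, 3rd ed., Cambridge Univ. Press, 1990.

\bibitem{KOO} S. Kerov, A. Okounkov, and G. Olshanski, The boundary of the Young graph with Jack edge multiplicities, \emph{Int. Math. Res. Not.} (1998).

\bibitem{Knutson} A. Knutson, Frobenius splitting, point-counting, and degeneration, arXiv:0911.4941.

\bibitem{KumarBook} S. Kumar, \emph{Kac--Moody Groups, their Flag Varieties and Representation Theory}, Birkh\"auser, 2002.

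\bibitem{Kumar} S. Kumar, Positivity in $T$-equivariant $K$-theory of flag varieties associated to Kac--Moody groups, \emph{J. Eur. Math. Soc.} 19 (2017).

\bibitem{KS} S. Kumar and K. Schwede, Richardson varieties have Kawamata log terminal singularities, \emph{Int. Math. Res. Not.} (2014).

\bibitem{LS} T. Lam and M. Shimozono, Dual graded graphs for Kac--Moody algebras, \emph{Algebra Number Theory} 1 (2007).

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem{LT} C. Lecouvey and P. Tarrago, Alcove random walks, $k$-Schur functions and the minimal boundary of the $k$-bounded partition poset, arXiv:1801.08313.

\bibitem{Marberg} E. Marberg, Positive specializations of $K$-theoretic Schur $P$- and $Q$-functions, arXiv:2512.23944.

\bibitem{Matveev} K. Matveev, Macdonald-positive specializations of the algebra of symmetric functions: proof of the Kerov conjecture, \emph{Ann. of Math.} 189 (2019).

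\bibitem{Mozes} S. Mozes, Reflection processes on graphs and Weyl groups, \emph{J. Combin. Theory Ser. A} 53 (1990).

\bibitem{Nazarov} M. L. Nazarov, Projective representations of the infinite symmetric group, \emph{Adv. Soviet Math.} 9 (1992).

\bibitem{PS} A. Pressley and G. Segal, \emph{Loop Groups}, Oxford Univ. Press, 1986.

\bibitem{Rietsch} K. Rietsch, Totally positive Toeplitz matrices and quantum cohomology of partial flag varieties, \emph{J. Amer. Math. Soc.} 16 (2003).

\bibitem{Thoma} E. Thoma, Die unzerlegbaren, positiv-definiten Klassenfunktionen der abz\"ahlbar unendlichen, symmetrischen Gruppe, \emph{Math. Z.} 85 (1964).

\bibitem{Verma} D.-N. Verma, M\"obius inversion for the Bruhat ordering on a Weyl group, \emph{Ann. Sci. \'Ecole Norm. Sup.} 4 (1971).

\bibitem{VK} A. M. Vershik and S. V. Kerov, Asymptotic theory of characters of the symmetric group, \emph{Funct. Anal. Appl.} 15 (1981).

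\bibitem{Willems} M. Willems, $K$-th\'eorie \'equivariante des tours de Bott. Application \`a la structure multiplicative de la $K$-th\'eorie \'equivariante des vari\'et\'es de drapeaux, \emph{Duke Math. J.} 132 (2006).

\bibitem{Yel} D. Yeliussizov, Positive specializations of symmetric Grothendieck polynomials, \emph{Adv. Math.} 363 (2020).

\end{thebibliography}

\end{document}
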